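\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\mean}{\operatorname*{mean}}

\title[Polynomial-time computability of the Lorenz attractor]{Polynomial-time computability of the Lorenz attractor and of its physical measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Lorenz attractor is computable in polynomial time, both as a set and as a statistical distribution. The long-time average of a polynomial observable can be found with $n$ correct digits in time polynomial in $n$. Polynomial time also suffices to decide whether a pixel of size $2^{-n}$ should be drawn in a picture of the attractor, and to estimate the physical measure of the pixel. The results hold for every singular hyperbolic attractor of a polynomial vector field in $\RR^3$.
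\end{abstract}

\maketitle

\section{Foreword}

Binder, Braverman, Rojas and Yampolsky \cite{BBRY} proved that the Brolin-Lyubich measure of a rational map is computable, and bounded the running time by an exponential. They motivated their work by the example of the Lorenz system. In this paper we return to that example.

\subsection*{The price of the modern paradigm}
A trajectory of the Lorenz equations \cite{Lorenz}
$$\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83 z$$
is too sensitive to be predicted for long. Tucker \cite{Tucker} proved that the system has an attractor $\Lambda$, and that almost every nearby orbit is distributed according to one probability measure $\mu$ on $\Lambda$. The accepted approach to chaos (see \cite{Palis,BBRY}) is to give up on trajectories and to compute $\Lambda$ and $\mu$ instead.

It is not obvious that this is a gain. An average along an orbit of length $t$ has a typical error of order $t^{-1/2}$, so each new digit multiplies the work by a hundred. Discretizing the phase space also has a cost which is exponential in the number of digits. Nor can one hope for a general theorem: there are non-computable Julia sets \cite{BY}, and logistic maps with non-computable physical measures \cite{RY}.

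\subsection*{Robust attractors, and the topic of this paper}
Let $X$ be a polynomial vector field in $\RR^3$, let $\Lambda$ be a \emph{singular hyperbolic} attractor of $X$, and let $\mu$ be its physical measure. The definitions are recalled in \S\ref{sec:dyn}. This class contains the hyperbolic chaotic attractors. By \cite{MPP} it also contains every robust chaotic attractor with an equilibrium, and hence, by \cite{Tucker}, the Lorenz attractor.

The algorithms below depend on $X$, and read its coefficients from an oracle. For the Lorenz equations no oracle is needed. Our main results are as follows.

\medskip\noindent
{\bf Theorem A.} {\it There is an algorithm which, given $n$ and the list of coefficients of a rational polynomial $\psi$ on $\RR^3$, computes $\int\psi\,d\mu$ with an error at most $2^{-n}$. Its running time is polynomial in $n$ and in the length of the list.}

\medskip\noindent
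In particular, $\mu$ is a computable measure in the sense of \cite{BBRY}. A discrete approximation of the whole of $\mu$ is too large to be written down in polynomial time. As with pictures of sets, the natural question is the cost of one pixel.

\medskip\noindent
{\bf Theorem B.} {\it There is an algorithm which, given $m$, $n$ and a point $p\in 2^{-m}\ZZ^3$, outputs a rational number $q$ with
$$\mu(B(p,2^{-m}))-2^{-n}\le q\le \mu(B(p,2\cdot2^{-m}))+2^{-n}.$$
Its running time is polynomial in $m$, $n$ and the length of $p$.}

\medskip\noindent
For Julia sets, the measure can be computable when its support is not \cite{BBRY}. No such gap occurs here.

\medskip\noindent
{\bf Theorem C.} {\it The set $\Lambda$ is computable in polynomial time. That is, given $m$ and $p\in2^{-m}\ZZ^3$, a polynomial-time algorithm outputs $1$ if $\dist(p,\Lambda)\le2^{-m}$, and $0$ if $\dist(p,\Lambda)\ge2\cdot2^{-m}$.}

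\medskip\noindent
These are statements of complexity theory. The degrees of our polynomial bounds are large, and we make no claim of practical efficiency.

\subsection*{Earlier work}
Gra\c ca, Rojas and Zhong \cite{GRZ} proved that geometric Lorenz attractors and their physical measures are computable. Galatolo and Nisoli \cite{GN} approximated invariant measures of Lorenz-like maps rigorously, by discretization. Neither work gives a bound polynomial in the number of digits, and we know of no earlier such bound for the Lorenz equations. Fast algorithms for invariant measures are known for analytic expanding Markov maps \cite{PJ,Wormell}, and for systems with added noise \cite{BGR}. Polynomial-time algorithms for drawing are known for hyperbolic Julia sets \cite{Braverman,Rettinger} and for Collet-Eckmann ones \cite{DY}.

The Lorenz flow has an equilibrium inside the attractor. In general, a singular hyperbolic attractor has no finite Markov partition, and its stable foliation is not analytic. We proceed as follows. A short piece of a curve is carried by the flow until it has grown by a fixed factor, with lengths measured relative to the speed $|X|$. It is then cut at random, by Bernstein polynomials, so that the cutting is analytic. Finally, all pieces which land in the same small cell are merged by Cauchy's formula. There are only polynomially many cells, and so the number of pieces never becomes exponential.

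Several ingredients are borrowed. The merging formula is a version of Rugh's construction for analytic hyperbolic maps \cite{Rugh}. Rescaling by $|X|$ is due to Liao (see \cite{GY}). Following a piece until it has grown is the idea behind Hofbauer's towers \cite{Hofbauer} and standard pairs \cite{Dolgopyat}. In \S\ref{sec:rate} we continue a Laplace transform in the manner of Pollicott \cite{Pollicott}.

\section{Singular hyperbolic attractors}\label{sec:dyn}

\subsection{The attractor and its physical measure}
Let $\phi_t$ be the flow of $X$. The letters $c$ and $C$ denote positive constants which depend on $X$ and may change from line to line.

By an \emph{attractor} we mean a compact invariant set $\Lambda$ which is not a single orbit, contains a dense forward orbit, and has a bounded open neighborhood $U$ with
$$\phi_t(\overline U)\subset U\text{ for }t>0,\qquad \bigcap_{t>0}\phi_t(U)=\Lambda.$$
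Such a neighborhood can be chosen arbitrarily small.

\begin{defn}
An attractor is \emph{singular hyperbolic} if its equilibria are hyperbolic, and there is a continuous invariant splitting $T_\Lambda\RR^3=E^s\oplus E^{cu}$ into a line and a plane such that for $t\ge0$,
\begin{gather*}
\|D\phi_t|E^s\|\le Ce^{-ct},\qquad |\det (D\phi_t|E^{cu})|\ge ce^{ct},\\
\|D\phi_t|E^s\|\cdot\|(D\phi_t|E^{cu})^{-1}\|\le Ce^{-ct}.
\end{gather*}
\end{defn}

On $\Lambda$ we have $X\in E^{cu}$. Replacing $X$ by an integer multiple, we assume that
\begin{equation}\label{eq:dom}
\|D\phi_1|E^s\|\cdot\|(D\phi_1|E^{cu})^{-1}\|\le10^{-3}.
\end{equation}

\begin{thm}[\cite{APPV}]
There is an invariant probability measure $\mu$ with support $\Lambda$ such that, for Lebesgue almost every $x\in U$ and every continuous $\psi$,
$$\frac1t\int_0^t\psi(\phi_ux)\,du\longrightarrow\int\psi\,d\mu.$$
\end{thm}

The strong stable foliation extends to $U$, and is H\"older continuous and absolutely continuous \cite{AM}. Call a smooth curve in $U$ \emph{transversal} if its tangent vector, $X$, and the stable direction are linearly independent. By absolute continuity, the above convergence holds at almost every point of any transversal curve.

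\subsection{The one-dimensional quotient}
We use the global Poincar\'e map of \cite{APPV,AM} in the following form.

\begin{thm}\label{thm:quot}
There are a finite disjoint union $Y$ of compact intervals, a smooth map $\iota:Y\to U$ which parametrizes transversal curves, and a partition of $Y$, up to a finite set, into finitely many open intervals $I$. There are also maps $f:\bigcup I\to Y$ and $\tau:\bigcup I\to[c,\infty)$, and an exponent $\alpha\in(0,1]$, such that on each $I$:
\begin{itemize}
\item[(a)] $|\phi_{\tau(a)+t}(\iota a)-\phi_t(\iota fa)|\le Ce^{-ct}$ for $t\ge0$;
\item[(b)] $f$ is $C^1$, and $|f'|\ge\max(2,ce^{c\tau})$;
\item[(c)] if $|a-b|\le e^{-C\tau(a)}$, then
$$|\tau(a)-\tau(b)|+\bigl|\log|f'(a)/f'(b)|\bigr|\le e^{C\tau(a)}|a-b|^\alpha;$$
\item[(d)] the point $f(a)$, and the arc $\phi_{[0,\tau(a)]}(\iota a)$ in the Hausdorff metric, are $\alpha$-H\"older functions of $a$.
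\end{itemize}
Moreover, there is a regular point $x_*\in\Lambda$ such that any sufficiently short transversal segment close to $x_*$ can be included among the curves.
\end{thm}

Let us explain how this is read off from \cite{APPV,AM}. Those papers construct finitely many cross-sections, foliated by center-stable leaves, and a return map whose return time is as large as we wish. The return map is smooth on each of finitely many strips, sends leaves into leaves, and expands transversal curves. The holonomy along the leaves is $C^{1+\alpha}$.

We take one curve across each section, and let $f$ be the return map followed by the holonomy. We let $\tau$ be the return time, corrected by the bounded H\"older time shift which puts $\phi_{\tau(a)}(\iota a)$ on the strong stable leaf of $\iota fa$. This gives (a). Property (b) is the expansion of area, and (c) follows from Gronwall's inequality.

For (d), put $r=|a-b|$. If $\tau(a)$ or $\tau(b)$ is less than a small multiple of $\log(1/r)$, Gronwall's inequality applies again. Otherwise both orbits make a long passage by the same equilibrium, whose unstable manifold is one-dimensional. They then stay within a power of $r$ of the same incoming orbit and the same outgoing separatrix.

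Finally, let $x_*$ be a point in the past of a point of $\Lambda$ interior to a section. A short segment near $x_*$ flows onto that section, and supplies one more branch of $f$. No branch leads back to it, so (b) can be arranged by rescaling its parameter.

\begin{lem}\label{lem:holder}
For some $\beta\in(0,1)$ and all small $z\in\CC$, the functions $g_z=e^{-z\tau}/|f'|$ are bounded and $\beta$-H\"older on each $I$, uniformly in $z$.
\end{lem}

\begin{proof}
By (b), $|g_z|\le Ce^{-c\tau/2}$. Let $r=|a-b|$ be small and $\tau(a)\le\tau(b)$. If $\tau(a)\le\frac{\alpha}{2C}\log\frac1r$, with $C$ as in (c), then $\log g_z$ changes by $O(r^{\alpha/2})$ between $a$ and $b$. Otherwise both $|g_z(a)|$ and $|g_z(b)|$ are bounded by a power of $r$.
\end{proof}

Let $\cB$ be the space of functions on $Y$ with finite norm
$$\|\rho\|=\|\rho\|_{L^1}+\sup_{0<r\le r_0}r^{-\beta}\int_Y\osc(\rho,B(a,r))\,da,$$
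where $\osc$ is the essential oscillation and $r_0$ is a small constant. This space contains the Lipschitz functions, and $\|\rho\|_\infty\le C\|\rho\|$. Define
$$L_z\rho(y)=\sum_{f(a)=y}g_z(a)\rho(a).$$
Since $f$ is piecewise expanding and $1/|f'|$ is piecewise $\beta$-H\"older, Keller's theorem applies.

\begin{thm}[\cite{Keller}]\label{thm:keller}
The operator $L_0$ is bounded on $\cB$, and its essential spectral radius is less than $1$. The map $f$ has an ergodic invariant probability measure with a density in $\cB$.
\end{thm}

\section{Computability}

\subsection{Standard subroutines}
We count bit operations, as in \cite{BY}, and use the following facts without further comment.

An orbit of $X$, real or complex, which stays in a fixed bounded set up to time $t$ can be computed with $n$ digits in time polynomial in $n+t$. One uses Taylor polynomials of degree $O(n+t)$ on time steps of constant length. Integrals along the orbit are found in the same way, and transversal crossings of planes are found by Newton's method.

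If a function is holomorphic and bounded by $K$ on $\{2r/3\le|z|\le3r/2\}$, then its mean over $|z|=r$ differs from its mean over $Q$ equally spaced points by
\begin{equation}\label{eq:trap}
O(K(2/3)^Q).
\end{equation}
Hence, if a holomorphic function on a disk can be evaluated in polynomial time, and the logarithm of its bound is polynomial, then its Taylor coefficients and its integrals within a smaller concentric disk can be computed in polynomial time.

At times we compare polynomially many numbers with a threshold whose exact value does not matter. We first shift the threshold slightly, away from all these numbers. The comparisons can then be made exactly.

\subsection{Sums over paths}
Let $D$ be the closed unit disk. Functions on closed disks and bidisks are assumed holomorphic in a neighborhood. We use the maximum norm in $\CC^2$.

\begin{defn}\label{def:graph}
A \emph{hyperbolic graph} is a finite directed graph, possibly with multiple edges, with the following data.
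\begin{itemize}
\item Each edge $e$ carries a \emph{weight} $\omega_e:D^2\to\CC$ and a map $G_e:D^2\to\CC^2$, real at real points, such that
$$|G_e(s,y)-(a_e(s-s_e),0)|\le1/10$$
for some real $a_e$, $s_e$ with $|a_e|\ge10$ and $|s_e|\le2/5$.
\item Each vertex carries a finite list of \emph{rewards} $(u,r,J)$. Here $J\subset[-\frac12,\frac12]$ is an interval, $u,r:D^2\to\CC$, the function $u$ is real at real points, and $|u(s,y)-s|\le1/10$.
\end{itemize}
\end{defn}

A point $\xi_0\in D^2$ \emph{follows} a path $e_1\dots e_l$ if all the points $\xi_j=G_{e_j}(\xi_{j-1})$ lie in $D^2$. Given a vertex $v_0$, an integer $T$ and a polynomial $\rho_0$, set
\begin{equation}\label{eq:Z}
Z=\sum\int\rho_0(s)\,\omega_{e_1}(\xi_0)\cdots\omega_{e_l}(\xi_{l-1})\,r(\xi_l)\,ds .
\end{equation}
The sum is over all paths from $v_0$ of length $0\le l<T$, and all rewards $(u,r,J)$ at the end of the path. The integral is over those real $s$ for which $\xi_0=(s,0)$ follows the path and $u(\xi_l)\in J$.

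\begin{prop}\label{prop:sum}
Suppose that there are at most $S$ vertices, edges and rewards. Suppose that all the data, including $\rho_0$ on $|s|\le3$, are bounded by $2^S$ and can be evaluated with $k$ digits in time polynomial in $S+k$. Then $Z$ can be computed with an error $2^{-n}$ in time polynomial in $S+T+n$.
\end{prop}

\begin{proof}
\emph{Pushing curves forward.} Let $\gamma:D\to D$ and $\rho:D\to\CC$ be holomorphic, and let $G_e=(G^1_e,G^2_e)$. By Rouch\'e's theorem, for $|s'|\le4$ the equation $G^1_e(s,\gamma(s))=s'$ has a unique solution $s=\sigma(s')$ in $D$, and $|\sigma|\le0.81$. On $|s'|\le3$ put
$$\gamma_e=G_e^2(\sigma,\gamma\circ\sigma),\qquad \rho_e=\sign(a_e)\,\sigma'\cdot(\rho\circ\sigma)\cdot\omega_e(\sigma,\gamma\circ\sigma).$$
Then $|\gamma_e|\le1/10$ and $|\rho_e|\le2^S\sup_D|\rho|$. In the same way, for a reward $(u,r,J)$ and $|s'|\le0.7$, the equation $u(s,\gamma(s))=s'$ has a unique solution $s=\sigma(s')$ in $D$. Let $R_v(\gamma,\rho)$ be the sum of the integrals
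$$\int_J\sigma'\cdot(\rho\circ\sigma)\cdot r(\sigma,\gamma\circ\sigma)\,ds'$$
over the rewards at $v$. Define $F_{v,0}=0$ and
\begin{equation}\label{eq:rec}
F_{v,l+1}(\gamma,\rho)=R_v(\gamma,\rho)+\sum_{e:v\to v'}F_{v',l}(\gamma_e,\rho_e).
\end{equation}
These functionals are linear in $\rho$, and $|F_{v,l}(\gamma,\rho)|\le K^l\sup_D|\rho|$ with $K=2^{O(S)}$. For real $\gamma$ the maps $\sigma$ are real and monotone. A change of variables therefore gives $Z=F_{v_0,T}(0,\rho_0)$.

\emph{Merging.} We write $y$ also for the constant function with value $y$. We claim that if $|\gamma|\le1/10$, then
\begin{equation}\label{eq:merge}
F_{v,l}(\gamma,\rho)=\mean_{|y|=1/2}F_{v,l}\Bigl(y,\frac{y\rho}{y-\gamma}\Bigr).
\end{equation}
Expand \eqref{eq:rec}, and fix one path and one reward at its end. For $s'\in J$, let $\sigma^\gamma(s')$ be the composition of the corresponding solutions $\sigma$. It is the unique $s\in D$ such that $(s,\gamma(s))$ follows the path and arrives with $u=s'$. The term which we have fixed equals
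\begin{equation}\label{eq:term}
\int_J(\sigma^\gamma)'\cdot(\rho\circ\sigma^\gamma)\cdot W(\sigma^\gamma,\gamma\circ\sigma^\gamma)\,ds',
\end{equation}
where $W(\xi_0)$ is the product of the signs, the weights and the function $r$ along the orbit of $\xi_0$.

For a constant curve $y\in D$, write $\Sigma(s',y)=\sigma^y(s')$. This function is holomorphic in both variables. By uniqueness,
$$\sigma^\gamma(s')=\Sigma(s',y_*),\quad\text{where }y_*=\gamma(\sigma^\gamma(s')).$$
Thus $y_*$ is a zero of $y-\gamma(\Sigma(s',y))$. By Rouch\'e's theorem it is the only zero in $|y|\le1/2$, and it is simple. Differentiating in $s'$, we get
$$(\sigma^\gamma)'=\frac{\partial_{s'}\Sigma}{1-\gamma'(\Sigma)\,\partial_y\Sigma}\quad\text{at }(s',y_*).$$
By the residue theorem, the integrand in \eqref{eq:term} equals
$$\frac1{2\pi i}\oint_{|y|=1/2}\frac{\partial_{s'}\Sigma\cdot\rho(\Sigma)\,W(\Sigma,y)}{y-\gamma(\Sigma)}\,dy.$$
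This is the integrand of the same term on the right side of \eqref{eq:merge}, and the claim follows.

\emph{The algorithm.} Put $\Phi_{v,l}(\zeta,y)=F_{v,l}(y,\zeta/(\zeta-\cdot))$. This function is holomorphic and bounded by $4K^l$ for $|\zeta|\ge4/3$, $y\in D$. Suppose that $\gamma$ and $\rho$ are holomorphic on $|s|\le3$, and $|\gamma|\le1/10$ there. Then \eqref{eq:merge} and Cauchy's formula in $s$ give
\begin{equation}\label{eq:kernel}
F_{v,l}(\gamma,\rho)=\mean_{|\zeta|=2,\ |y|=1/2}\ \frac{y\rho(\zeta)}{y-\gamma(\zeta)}\,\Phi_{v,l}(\zeta,y).
\end{equation}
By \eqref{eq:trap}, replacing the mean by a mean over a $Q\times Q$ grid makes an error $O(K^l(2/3)^Q\sup|\rho|)$.

Formula \eqref{eq:kernel} applies to every pair $(\gamma_e,\rho_e)$. So \eqref{eq:rec} becomes an approximate affine recursion in $l$ for the values of $\Phi_{v,l}$ on the grid. There are at most $SQ^2$ such values. The coefficients of the recursion involve only constant curves. They are computable in polynomial time, as each $\sigma$ is found by iterating a uniform contraction. One step of the recursion multiplies the accumulated error by at most $CK$. We run it for $T$ steps, and then apply \eqref{eq:kernel} to $(0,\rho_0)$. It suffices to take $Q$ and the working precision equal to $C(ST+n)$.
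\end{proof}

\section{Computability of time averages}

\subsection{Some preliminaries}\label{sec:rate}
Uniform averages over time converge too slowly for us. We average instead against the probability densities
$$K_N(t)=t^Ne^{-t}/N!,\qquad t\ge0.$$
This gives exponential convergence without any assumption of mixing.

\begin{prop}\label{prop:rate}
For every Lipschitz function $\psi$ on $U$ and every probability density $\rho\in\cB$,
$$\Bigl|\int_0^\infty K_N(t)\int_Y\psi(\phi_t\iota a)\rho(a)\,da\,dt-\int\psi\,d\mu\Bigr|\le Ce^{-cN}\|\psi\|_{\Lip}\|\rho\|.$$
Here $\|\psi\|_{\Lip}$ includes the supremum of $|\psi|$.
\end{prop}

\begin{proof}
We first check that $L_z$ is bounded on $\cB$, uniformly for small $z$. Consider one branch $I$ and a radius $r$. The points within $r$ of the ends of $f(I)$ contribute $O(r\|\rho\|)$ to the integral of the oscillation. For any other point $y=f(a)$, Lemma~\ref{lem:holder} shows that the preimage of $B(y,r)$ lies in $B(a,r_a)$, where $r_a=Cr(e^{-c\tau(a)}+r^\beta)$. The oscillation of this branch of $L_z\rho$ on $B(y,r)$ is then at most
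$$Cr^\beta\|\rho\|+|g_z(a)|\osc(\rho,B(a,r_a)).$$
Note that $|g_z(a)|\,dy=|e^{-z\tau(a)}|\,da$. By Theorem~\ref{thm:quot}(b), the set $\{j\le\tau<j+1\}$ has measure $O(e^{-cj})$. The integral of the second term over this set is therefore at most
$$Ce^{|z|j}\|\rho\|\min\{r^\beta(e^{-cj}+r^\beta)^\beta,\,e^{-cj}\}\le Ce^{|z|j}e^{-c\beta j/2}r^\beta\|\rho\|.$$
For small $z$ we can sum over $j$, which proves the bound. Since $L_z\rho(y)$ is holomorphic in $z$, Cauchy's formula shows that $z\mapsto L_z$ is holomorphic in the operator norm.

By Theorem~\ref{thm:keller}, $1-L_z$ is a Fredholm operator of index zero on $\cB$ for small $z$. If $\operatorname{Re}z>0$, then $L_z$ is a strict contraction of $L^1$, so $1-L_z$ is injective and hence invertible. By the analytic Fredholm theorem, $(1-L_z)^{-1}$ is meromorphic near $0$. Fix $z_1>0$ so that it has no poles in $0<|z|\le z_1$.

For $\operatorname{Re}z>0$ set
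$$\Psi_z(a)=\int_0^\infty e^{-zt}\psi(\phi_t\iota a)\,dt,\qquad R(z)=\int_Y\Psi_z\,\rho\,da.$$
Then $\Psi_z=A_z+e^{-z\tau}\Psi_z\circ f$, where
$$A_z(a)=\int_0^{\tau(a)}\! e^{-zt}\psi(\phi_t\iota a)\,dt+e^{-z\tau(a)}\!\int_0^\infty\! e^{-zt}\bigl[\psi(\phi_{\tau(a)+t}\iota a)-\psi(\phi_t\iota fa)\bigr]dt.$$
By Theorem~\ref{thm:quot}(a,b), $A_z$ extends holomorphically to $|z|\le z_1$ as an element of $L^1$, with norm $O(\|\psi\|_{\Lip})$, provided that $z_1$ is small. Iterating the identity gives
$$R(z)=\int_YA_z\cdot(1-L_z)^{-1}\rho\,da.$$
So $zR(z)$ is meromorphic in $|z|\le z_1$, with no pole except possibly at $0$. As $z\searrow0$ it tends to $\int\psi\,d\mu$, because the time averages converge at almost every point $\iota a$. Hence
$$R(z)-z^{-1}\int\psi\,d\mu$$
is holomorphic in $|z|\le z_1$. By the maximum principle it is $O(\|\psi\|_{\Lip}\|\rho\|)$ there.

For a small $c>0$, the disk $|z-1|\le1+c$ is covered by $\{|z|\le z_1\}$ and $\{\operatorname{Re}z\ge c\}$. The same bound thus holds on this disk. The $N$-th Taylor coefficient of our function at $z=1$ is $(-1)^N$ times the difference in the statement, and Cauchy's estimate completes the proof.
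\end{proof}

\subsection{Cross-sections at the scale of the speed}
The \emph{relative distance} from a regular point $x$ to a point $x'$ is $|x'-x|/|X(x)|$. From now on $\eps$ is a small constant. The constants in $O(\cdot)$ do not depend on it.

Call a real matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ \emph{admissible} if
$$C_0^{-1}\le|a|\le C_0,\qquad C_0^{-1}\le|d|\le10^{-2}\min(1,|a|),\qquad |b|,|c|\le\eps.$$
The constant $C_0$ is chosen in the next lemma, independently of $\eps$.

\begin{lem}\label{lem:step}
There are $\eps_1>0$, an open set $\Omega\subset U$ of regular points which contains all regular points of $\Lambda$, and a polynomial-time rule which assigns rational vectors $\ee_1(x),\ee_2(x)$ to $x\in\Omega$, with the following properties. Let $\Pi(x)$ be the plane with coordinates $w\mapsto x+w_1\ee_1(x)+w_2\ee_2(x)$.
\begin{enumerate}
\item The matrices $(X,\ee_1,\ee_2)/|X|$ and their inverses are $O(1)$, and the direction of $\ee_1$ is transversal. At points within relative distance $\eps_1$ of each other, the vectors $\ee_i$ agree up to signs and a relative error $\eps$.
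\item Let $x\in\Omega$, and let $x^+$ be at relative distance $\eta\le\eps_1$ from $\phi_1x$. Then $x^+\in\Omega$. The flow defines a map $H:\Pi(x)\to\Pi(x^+)$, with a transition time $1+O(|w|+\eta)$. Both are holomorphic for complex $|w|\le\eps_1$. The second derivatives of $H$ are $O(1)$, and $DH(w)$ is admissible for real $w$.
\end{enumerate}
\end{lem}

We call such a map $H$ a \emph{step}.

\begin{proof}
Extend the splitting continuously to a neighborhood of $\Lambda$. Let $\Omega$ consist of the regular points of $U$ at which $X$ lies in an open cone of small aperture around $E^{cu}$. If $U$ is small enough, then by \eqref{eq:dom} the map $D\phi_1$ at least halves this aperture. It also carries $X$ to $X$. On a ball of relative radius $\eta$, the field $X$ changes by a relative amount $O(\eta)$. Hence $x^+\in\Omega$ if $\eps_1$ is small.

Let $\ee_2/|X|$ approximate a unit vector of $E^s$. Let $\ee_1/|X|$ approximate a unit vector of $E^{cu}$ orthogonal to $X$. Only a fixed accuracy is needed, so a finite table of the splitting suffices. This gives (1).

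The rescaled fields $w\mapsto X(x+|X(x)|w)/|X(x)|$ are polynomials with uniformly bounded coefficients, and have unit length at $w=0$. Also, $|X|$ changes by a bounded factor in unit time. The implicit function theorem thus gives $H$ and its transition time, with uniform bounds.

It remains to check admissibility. Consider the limiting case in which $x\in\Lambda$, the direction of $X$ is replaced by an arbitrary unit vector $v\in E^{cu}_x$, the frames are exact, and $w=0$, $\eta=0$. The matrix is then diagonal, with
$$|a|=\frac{|\det(D\phi_1|E^{cu})|}{|D\phi_1v|^2},\qquad |d|=\frac{\|D\phi_1|E^s\|}{|D\phi_1v|}.$$
By \eqref{eq:dom}, $|d|\le10^{-3}\min(1,|a|)$. The pairs $(x,v)$ form a compact set, which determines $C_0$. Admissibility follows by continuity, once the aperture, $U$, the error of the table and $\eps_1$ are small.
\end{proof}

For a matrix $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ write $a(M)=a$ and $\kappa(M)=\det M/a$.

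\begin{lem}\label{lem:prod}
Let $M$ be a product of $k\ge1$ admissible matrices. Then
$$|b|+|c|=O(\eps|a|),\qquad|\kappa(M)|\le50^{-k}\min(1,|a|),\qquad\|M\|=O(|a|).$$
If $M'$ is another such product, then $a(M'M)=a(M')a(M)(1+O(\eps^2))$. If each factor of $M$ is changed by at most $\eta\le1/k$ and remains admissible, then $\kappa(M)$ changes by a factor $1+O(k\eta)$.
\end{lem}

\begin{proof}
An admissible matrix acts on slopes by $\theta\mapsto(c+d\theta)/(a+b\theta)$. This map contracts the interval $|\theta|\le2C_0\eps$ into itself by a factor at least $2$. This proves the bound on $c$, and transposition gives the bound on $b$. Multiplying on the left by a further factor multiplies the upper left entry by $a+b\theta=a(1+O(\eps^2))$, and the determinant by $ad(1+O(\eps^2))$. Here $a,b,d$ are the entries of that factor, and $\theta$ is the slope of the first column of the product. The bounds on $\kappa$ and $\|M\|$ follow, and the formula for $a(M'M)$ follows from the bounds on $b$ and $c$. Finally, by contraction, a perturbation of the factors changes each slope by $O(\eta)$.
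\end{proof}

\subsection{The graph of cells}\label{sec:cells}
Let $N$ be a large integer, and put
$$T=16N,\qquad h=T^{-6}.$$
A \emph{cell} is a point $v\in\Omega$ together with the chart $(s,y)\mapsto v+h(s\ee_1(v)+y\ee_2(v))$ of $\Pi(v)$. The initial cell $v_0$ is a fixed rational point close to the point $x_*$ of Theorem~\ref{thm:quot}. We include a fixed segment through $v_0$ in the direction $\ee_1(v_0)$ among the curves $\iota$. All other cells will be \emph{grid points}: points $v\in h^22^{-j}\ZZ^3$ with $2^{-j-2}\le|X(v)|\le2^{-j+2}$ for some $j\in\ZZ$.

We define the edges which leave a cell $v$. Let $x_j=\phi_jv$. Let $M_j$ be the derivative at $0$ of the composition of steps $\Pi(x_0)\to\dots\to\Pi(x_j)$, and let $a_j=a(M_j)$. Let $k$ be the first index with $|a_k|>20$. If there is no such index up to $T$, put $k=T$ and call the cell \emph{terminal}. In both cases $|a_j|=O(1)$ for $j\le k$.

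Let $w^j$ be the image in $\Pi(x_j)$ of the point with chart coordinates $(s,y)\in D^2$. We claim that for $j\le k$,
\begin{equation}\label{eq:affine}
w^j=hM_j\binom sy+O(Th^2|a_j|).
\end{equation}
Indeed, by induction, $|w^i|=O(h|a_i|)$ for $i<j$. So the $i$-th step differs from its linear part by $O(h^2|a_i|^2)$. By Lemma~\ref{lem:prod}, the later linear parts multiply this error by $O(|a_j/a_i|)$. Summing over $i$ proves \eqref{eq:affine}. Since $Th\le\eps$ for large $N$, Lemma~\ref{lem:prod} now gives
\begin{equation}\label{eq:coords}
w^j_1=ha_j(s+O(\eps)),\qquad |w^j_2|\le h(50^{-j}+O(\eps)).
\end{equation}
Note that $a_j$ may become very small along the way. This does no harm.

Suppose that $v$ is not terminal. Consider the Bernstein polynomials and their nodes,
$$P_i(s)=\binom{T^2}{i}\Bigl(\frac{1+s}2\Bigr)^i\Bigl(\frac{1-s}2\Bigr)^{T^2-i},\qquad s_i=-1+\frac{2i}{T^2},\qquad 0\le i\le T^2.$$
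For each $i$ with $|s_i|\le2/5$ we create an edge $e$, and write $s_e=s_i$, $P_e=P_i$. The edge ends at a grid point $v_e$ at relative distance $O(h^2)$ from $x_k+ha_ks_e\ee_1(x_k)$. It consists of the $k$ steps
$$\Pi(x_0)\to\dots\to\Pi(x_{k-1})\to\Pi(v_e).$$
By Lemma~\ref{lem:step}, $v_e\in\Omega$. Let $G_e$ be the composition of these steps in the charts of $v$ and $v_e$. Let $\tau_e(s,y)=k+O(Th)$ be the transition time.

By Lemma~\ref{lem:step}(1), the passage from $\Pi(x_k)$ to $\Pi(v_e)$ is a translation by $-(ha_ks_e,0)$, up to signs of the coordinates and an error $O(\eps h)$. Together with \eqref{eq:coords}, this shows that
$$|G_e(s,y)-(a_e(s-s_e),0)|\le1/50+O(\eps)\le1/10,\qquad a_e=\pm a_k,$$
as Definition~\ref{def:graph} requires.

A terminal cell has one edge, which consists of its $T$ steps and has $P_e=1$. This edge ends at a dummy vertex with no edges and no rewards, and we put $G_e(s,y)=(10s,0)$.

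We keep only the cells which can be reached from $v_0$ along at most $T$ edges. Each step changes $|X|$ by a bounded factor, so only $O(T^2)$ values of $j$ occur in the definition of grid points. The equilibria in $U$ are finite in number and nondegenerate, so each $j$ gives $O(h^{-6})$ grid points. \emph{Thus the graph has polynomial size in $N$}, and it can be constructed in polynomial time.

\subsection{Proof of Theorem A}\label{sec:A}
Give the edges the weights
$$\omega_e(s,y)=P_e(s)\,e^{-z\tau_e(s,y)},$$
and let $\rho_0$ be the probability density on $[-1,1]$ proportional to $(1-s^2)^{T^2}$.

These data describe a random experiment. Choose $s$ with density $\rho_0$, and let $x$ be the point of the cell $v_0$ with coordinates $(s,0)$. When the orbit of $x$ is in a nonterminal cell, with coordinates $(s,y)$, choose an index $i$ with probability $P_i(s)$, and go along the corresponding edge. In a terminal cell, go along its only edge and stop. We also stop after $T$ edges, or if the chosen index has no edge, or if the new coordinates are outside $D^2$. The resulting sequence of edges is the \emph{itinerary}. The choices affect only the itinerary, and not the orbit of $x$.

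Call an outcome \emph{good} if initially $|s|\le1/5$, and at each choice $|s_i-s|\le1/(10\max_e|a_e|)$. The numbers $a_e$ are bounded, so by Hoeffding's inequality an outcome fails to be good with probability $O(Te^{-cT^2})$. For a good outcome, induction shows that $|s|\le1/5$ in every cell visited. Such an itinerary consists of at least $T$ steps, and so it covers the time interval $[0,T/2]$. Note that
\begin{equation}\label{eq:tail}
\int_{T/2-3}^\infty K_N(t)\,dt=O(2^Ne^{-T/4})=O(2^{-N}).
\end{equation}

For each edge $e$ leaving $v$, put at $v$ the reward with $u=s$, $J=[-\frac12,\frac12]$, and
$$r(s,y)=P_e(s)\int_0^{\tau_e(s,y)}e^{-zt}\psi(\phi_t\xi)\,dt,$$
where $\xi$ is the point of the cell with coordinates $(s,y)$. The sum \eqref{eq:Z} is now an entire function $Z(z)$. It is the expectation of the integral of $e^{-zt}\psi(\phi_tx)$ over the times spent on those edges of the itinerary which start with $|s|\le1/2$. Passing to
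$$Z_N=(-1)^NZ^{(N)}(1)/N!$$
replaces $e^{-zt}$ by $K_N(t)$. By \eqref{eq:tail} and the estimate for good outcomes,
$$Z_N=\mathbb E\int_0^\infty K_N(t)\psi(\phi_tx)\,dt+O\bigl(2^{-N}\sup\nolimits_U|\psi|\bigr).$$
The distribution of $x$ has a density on $Y$ whose Lipschitz norm is polynomial in $N$. By Proposition~\ref{prop:rate},
$$\Bigl|Z_N-\int\psi\,d\mu\Bigr|\le Ce^{-cN}\|\psi\|_{\Lip}.$$

Let $l$ be the length of the list of coefficients of $\psi$. Then $\|\psi\|_{\Lip}\le2^{Cl}$, and for $N=C(n+l)$ the error is less than $2^{-n-1}$. For $|z-1|\le1$, the hypotheses of Proposition~\ref{prop:sum} hold with $S$ polynomial in $N$, since all the complex orbits involved stay in a fixed bounded set. So $Z(z)$ can be evaluated in polynomial time, and $\log^+|Z(z)|$ has a polynomial bound. Hence the Taylor coefficient $Z_N$ is computable in polynomial time. \qed

\section{Pixels}

\subsection{Proof of Theorem B}
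Let $\delta=2^{-m}$, with $m\ge1$, and $N=C(m+n)$. We use the cells, the weights and the random experiment of \S\ref{sec:A}, with new rewards. A reward attached to an edge $e$ will always contain the factor $P_e$.

Each reward will pay the integral of $e^{-zt}$ over some interval of time. Let $\mathcal T$ be the set of all times paid for in a given outcome. We shall arrange that no time is paid for twice, and that for good outcomes,
\begin{equation}\label{eq:sandwich}
\begin{aligned}
t\in\mathcal T\ &\Longrightarrow\ \phi_tx\in B(p,1.7\delta),\\
\phi_tx\in B(p,1.3\delta),\quad 2m+4\le t\le T/2-3\ &\Longrightarrow\ t\in\mathcal T.
\end{aligned}
\end{equation}

Let us see why this suffices. As before, we can compute $Z_N=\mathbb E\int_{\mathcal T}K_N\,dt$ in polynomial time. The times excluded in \eqref{eq:sandwich} have weight $O(2^{-N})$, by \eqref{eq:tail} and the bound $K_N(t)\le(et/N)^N$. Choose functions $\psi_\pm$ with Lipschitz norms $O(1/\delta)$ such that
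$$1_{B(p,1.2\delta)}\le\psi_-\le1_{B(p,1.3\delta)},\qquad1_{B(p,1.7\delta)}\le\psi_+\le1_{B(p,2\delta)}.$$
Applying Proposition~\ref{prop:rate} to them, we obtain
\begin{equation}\label{eq:B}
\mu(B(p,1.2\delta))-2^{-n-1}\le Z_N\le\mu(B(p,2\delta))+2^{-n-1},
\end{equation}
which implies the theorem. We may assume that $p$ lies in a fixed bounded set. There are two cases.

\medskip\noindent
{\bf Large pixels: $\delta\ge T^{-4}|X(p)|$.} Consider an edge $e$ with $k$ steps which leaves $v$. For $\theta\in[0,1]$, the position of our orbit at time $\theta\tau_e$ after leaving the cell is at relative distance $O(Th)$ from $\phi_{\theta k}v$. On $B(p,3\delta)$ we have $|X|=O(T^4\delta)$. So if either point is in $B(p,2\delta)$, their distance is $O(\delta/T)$.

Divide $[0,1]$ into intervals of length $T^{-7}$. Let $\Theta_e$ be the union of those intervals whose midpoint $\theta$ satisfies $\phi_{\theta k}v\in B(p,1.5\delta)$. The reward with $u=s$, $J=[-\frac12,\frac12]$ and
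$$r=P_e\,\tau_e\int_{\Theta_e}e^{-z\theta\tau_e}\,d\theta$$
satisfies \eqref{eq:sandwich}.

\medskip\noindent
{\bf Small pixels: $\delta<T^{-4}|X(p)|$.} The cells now need not resolve the pixel. A reward can test the unstable coordinate exactly, by the choice of $J$. We shall recover the stable coordinate from the itinerary, by comparing it with the past of $p$.

\emph{Sites and encounters.} A \emph{site} is a pair $(\Pi,t)$, where $\Pi$ is one of the planes of \S\ref{sec:cells}, $-2\le t\le2m+2$, and $\phi_{-t}p$ is a point of $\Pi$ whose coordinates $q$ satisfy $|q|\le CT^{-2}$. The site is \emph{near} if $|q|\le T^{-2}$. We follow the orbit of $p$ only while it stays in a fixed large ball. The times of distinct sites on one plane differ by at least a constant. There are thus polynomially many sites, and they can be listed in polynomial time.

A step $H:\Pi\to\Pi^+$ sends a near site $(\Pi,t)$ to a site $(\Pi^+,t^+)$, where $t^+=t-1+O(T^{-2})$. Likewise, a near site on $\Pi^+$ has a preimage on $\Pi$. (We need these statements only within the indicated range of times.) An \emph{encounter} is a step of the itinerary together with a near site for which $t>0\ge t^+$.

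Let $\Pi_p$ be the plane through $p$ orthogonal to $X(p)$. At an encounter, the orbit of $x$ crosses $\Pi_p$ at relative distance $O(T^{-2})$ from $p$. The times of successive images of a site decrease, so distinct encounters give distinct crossings. Conversely, suppose that the orbit passes through $B(p,2\delta)$ at a time in the range given in \eqref{eq:sandwich}. The orbit crosses the planes of the itinerary at points with coordinates $O(h)$. So the planes crossed just before and just after this passage carry sites with $|q|=O(T^{-4})$, and the passage gives an encounter.

\emph{The stable coordinate.} Number the planes of the itinerary consecutively. Let $w^l$ be the point at which the orbit of $x$ crosses the $l$-th plane, so that $|w^l|=O(h)$. Consider an encounter at the step which starts on the $j$-th plane, with the site $q^j$. Take its successive preimages $q^{j-1},q^{j-2},\dots$. Stop at the first site $q^i$ which is not near, or at $i=j-m$, whichever comes first. We call $q^i$ the \emph{mark} of the encounter. If the itinerary begins too late for the mark to exist, we pay nothing. This can only happen before the time $2m+4$.

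Let $M$ be the derivative at $q^i$ of the composition of the steps from the $i$-th plane to the $j$-th. It is the derivative of a transition along the orbit of $p$, and so \emph{it depends only on the two sites}. Put
$$\Delta^l=w^l-q^l,\qquad\Delta=\Delta^j,\qquad\hat\Delta=(\Delta_1,\,-\kappa(M)q_2^i).$$
We claim that
\begin{equation}\label{eq:hat}
|\hat\Delta-\Delta|=O(\eps|\Delta|+\eps\delta).
\end{equation}

We have $\Delta=\tilde M\Delta^i$, where each factor of $\tilde M$ is the average of the derivative of a step over the segment from $q^l$ to $w^l$. These factors are admissible, and are within $O(T^{-2})$ of the factors of $M$. By Lemma~\ref{lem:prod}, $\kappa(\tilde M)=\kappa(M)(1+O(1/T))$. If $\tilde a,\tilde c$ form the first column of $\tilde M$, then
$$\Delta_2=(\tilde c/\tilde a)\Delta_1+\kappa(\tilde M)\Delta_2^i.$$
Since $\Delta_2^i=-q_2^i+O(h)$, it follows that
$$|\hat\Delta-\Delta|=O\bigl(\eps|\Delta|+|\kappa(M)|\,(|\Delta^i|/T+h)\bigr).$$
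If $i=j-m$, then $|\kappa(M)|\le50^{-m}\le\delta$, and \eqref{eq:hat} follows. Otherwise $|\Delta^i|\ge T^{-2}/2$, and so $h\le|\Delta^i|/T$. Moreover, $\|\tilde M^{-1}\|=O(1/|\kappa(\tilde M)|)$ by Lemma~\ref{lem:prod}, which gives $|\kappa(M)||\Delta^i|=O(|\Delta|)$. This proves \eqref{eq:hat} in the second case as well.

\emph{The reward.} Let $L:\RR^2\to X(p)^\perp$ be the derivative at $q^j$ of the transition from the $j$-th plane to $\Pi_p$. Then $|L\Delta|$ is comparable to $|X(p)||\Delta|$. Let $t_*$ be the time at which the orbit crosses $\Pi_p$, and put
$$V=tX(p)+L\hat\Delta.$$
For $|t|\le T^{-2}$, Taylor's formula and \eqref{eq:hat} give
$$|\phi_{t_*+t}x-p-V|=O(\eps)(|V|+\delta)\le(|V|+\delta)/100.$$
Once the site and the mark are given, $V$ is a known affine function of $(\Delta_1,t)$. In the $(\Delta_1,t)$-plane, choose $O(1)$ disjoint rectangles whose union contains $\{|V|\le1.4\delta\}$ and is contained in $\{|V|\le1.6\delta\}$. On them $|t|=O(T^{-4})$. We pay for the time $t_*+t$ when $(\Delta_1,t)$ lies in one of the rectangles. This ensures \eqref{eq:sandwich}.

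Each rectangle gives a reward in the sense of Definition~\ref{def:graph}. Indeed, let $e$ be the edge which contains the step of the encounter. By \eqref{eq:coords}, on the cell where $e$ starts we have $w^j_1=ha\,u(s,y)$ with a known constant $a$ and $|u-s|\le1/10$. The condition on $\Delta_1$ thus reads $u\in J$ for an interval $J$. We intersect $J$ with $[-\frac12,\frac12]$, which changes nothing for good outcomes. The function $r$ is $P_e$ times the integral of $e^{-z(t_e(s,y)+t)}$ over the other side of the rectangle. Here $t_e$ is the holomorphic transition time from the cell to $\Pi_p$.

\emph{Remembering the mark.} The reward depends on the mark, which may lie on an earlier edge. We therefore enlarge the graph. Besides the original vertices, it has copies of them labeled by a candidate mark, the current site, and the number of steps, at most $m$, made since the mark. All copies of an edge carry the same map and the same weight.

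For each original edge and each site on the first plane of one of its steps, we add a copy of the edge which takes this site as a candidate mark. Labels are updated along the steps. A labeled path is dropped as soon as a site after the mark is not near, or more than $m$ steps have been made. The reward of an encounter is paid on a labeled path precisely when the candidate is the mark of this encounter, that is, when the candidate is not near or is $m$ steps old. If the mark and the encounter lie on the same edge, the reward is put at the original vertex.

Every encounter which has a mark is then counted exactly once in \eqref{eq:Z}. The enlarged graph still has polynomial size, and Proposition~\ref{prop:sum} applies. \qed

\subsection{A comparison of the measure and its support}
To see the attractor through its measure, we need to know that no part of it is too light.

\begin{prop}\label{prop:lower}
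For all $x\in\Lambda$ and $\delta\in(0,1/2]$ we have $\mu(B(x,\delta))\ge c\delta^C$.
\end{prop}

Let $\nu$ be the ergodic measure of Theorem~\ref{thm:keller}, and let $Y_\nu$ be its support. The first assertion below is proved by the argument of Li and Yorke \cite{LY}.

\begin{lem}\label{lem:lower}
The set $Y_\nu$ is a finite union of nondegenerate intervals, and $\nu(J)\ge c|J|^C$ for every interval $J\subset Y_\nu$.
\end{lem}

\begin{proof}
The density of $\nu$ is in $\cB$, so it is bounded below by a positive constant on some open interval $J_0$. Let $W=\bigcup_{k\ge0}f^k(J_0)$, where the points of the partition are discarded before each application of $f$. This set is open, and by ergodicity $\overline W=Y_\nu$.

A component of $W$ which contains no point of the partition is mapped into a component at least twice as long. So any chain of such components is finite. The remaining components are finite in number, and each is mapped into finitely many components. Every component is reached from the one containing $J_0$. Hence $W$ has finitely many components.

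Consider the germs of one-sided neighborhoods contained in $Y_\nu$. The map $f$ acts on them. Call a germ \emph{heavy} if a bound $\nu(J)\ge c|J|^C$ holds for all subintervals of one of its representatives. The branches of $f$ are H\"older and $\nu(fJ)\ge\nu(J)$, so the image of a heavy germ is heavy. Thus all germs at points of $W$ are heavy, and only finitely many germs are not.

By invariance of $\nu$, every germ in $Y_\nu$ has a preimage in $Y_\nu$. The preimages of a germ which is not heavy are not heavy either. It follows that $f$ permutes these finitely many germs, and that each has exactly one preimage in $Y_\nu$. Let $J$ be a short representative of one of them. Pulling $J$ back around its cycle, we obtain a representative with the same measure and at most half the length. Repeating this gives $\nu(J)=0$, which is impossible. So all germs are heavy, and the lemma follows by compactness.
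\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\sigma_t$ be the suspension semiflow of $f$ on $\{(a,u):0\le u<\tau(a)\}$. Let $\hat\nu$ be its invariant probability measure proportional to $\nu\times du$. Put $\pi(a,u)=\phi_u\iota a$, and let $\mu_t$ be the image of $\hat\nu$ under $\phi_t\circ\pi$. Summing Theorem~\ref{thm:quot}(a) over successive returns, we get
$$|\phi_{t+t'}\circ\pi-\phi_t\circ\pi\circ\sigma_{t'}|\le Ce^{-ct}\qquad\text{for all }t,t'\ge0.$$
So $\mu_t$ and $\mu_{t+t'}$ can be coupled at a distance at most $Ce^{-ct}$. The averages of $\mu_{t+t'}$ over $t'$ converge to $\mu$. Hence $\mu_t$ and $\mu$ can be coupled in the same way. Take $t=C\log(1/\delta)$ so that this distance is at most $\delta/8$.

Since $x$ is in the support of $\mu$, there is a pair $(a,u)$ with $a\in Y_\nu$ in some interval $I$, such that $|\phi_t\pi(a,u)-x|\le\delta/4$. Let $r=\delta^{C_1}$, with $C_1$ large. By Lemma~\ref{lem:lower}, there is an interval $J\subset Y_\nu\cap I$ of length $r$ which contains $a$. By Theorem~\ref{thm:quot}(d), for each $a'\in J$ there is a set of values $u'$, of length at least $r$, for which
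$$|\pi(a',u')-\pi(a,u)|\le Cr^\alpha.$$
The map $\phi_t$ expands distances in $U$ by at most $Ce^{Ct}$. So if $C_1$ is large, it sends all these points into $B(x,\delta/2)$. Therefore
$$\mu(B(x,\delta))\ge\mu_t(B(x,\delta/2))\ge cr\,\nu(J)\ge c\delta^C.\qedhere$$
\end{proof}

\subsection{Proof of Theorem C}
Let $\delta=2^{-m}$. If $\dist(p,\Lambda)\le\delta$, then $B(p,1.2\delta)$ contains a ball of radius $\delta/10$ centered on $\Lambda$. By Proposition~\ref{prop:lower}, its measure is at least $2^{-n+2}$ for $n=C(m+1)$. If $\dist(p,\Lambda)\ge2\delta$, then $\mu(B(p,2\delta))=0$.

Compute the number $Z_N$ in \eqref{eq:B} with an error at most $2^{-n-1}$. The result is at least $3\cdot2^{-n}$ in the first case, and at most $2^{-n}$ in the second. We output $1$ if and only if it exceeds $2\cdot2^{-n}$. The running time is polynomial in $m$ and the length of $p$. \qed

\end{document}
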